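\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathcal T}
\newcommand{\NN}{\mathcal N}
\newcommand{\Sing}{\mathfrak S}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Prime progressions with very smooth difference]{The Hardy--Littlewood formula for progressions of primes with very smooth common difference}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{11N13, 11B30, 11P32}

\begin{abstract}
We prove the Hardy--Littlewood formula for the number of $k$-term progressions of primes up to $x$ with a prescribed difference $d$, for almost every $y$-smooth $d\leq x$ and almost every $y$ in a range starting at $\exp((\log\log\log x)^{C})$. At the bottom of this range there are only $\exp((\log x)^{o(1)})$ such differences. The result extends to general systems of linear forms in two variables.

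The main new tool is an inequality of Tur\'an--Kubilius type for the Gowers norms, whose error term is additive and small enough for it to be applied $\log\log x$ times in succession. We combine it with a Cauchy--Schwarz argument that needs no additive structure in the set of differences, and with the recently announced zero-free half-plane for Dirichlet $L$-functions.
\end{abstract}

\maketitle

\section{Introduction}

Hardy and Littlewood \cite{HL} predicted how often $n,n+d,\dots,n+(k-1)d$ are all prime when $d$ is given. No admissible case of their prediction with $k\geq2$ has been proved. What can be done is to let $d$ vary, and a natural measure of progress is how little variation one needs.

Green and Tao \cite{GT} let $d$ range over all integers up to $x$, and found a lower bound of the right order for the total number of progressions. The asymptotic formula came from the later work of Green, Tao and Ziegler \cite{GT-linear,GT-MN,GTZ}, which shows that the prediction is correct for almost all $d\leq x$. Tao and Ziegler \cite{TZ-poly} obtained asymptotics with $d$ restricted to the values of a polynomial. Matom\"aki, Radziwi\l\l, Shao, Tao and Ter\"av\"ainen \cite{MRSTT} did so for $d\leq x^{1/3+\eps}$. In each of these theorems the number of differences is at least a fixed power of $x$. For lower bounds much less is needed: the differences up to a power of $\log x$ suffice, by work of Tao and Ziegler \cite{TZ-narrow} and Shao \cite{Shao}. Those arguments rest on Szemer\'edi's theorem and do not give the asymptotic.

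We prove the asymptotic formula along a prescribed family of differences which is far smaller than any power of $x$. An integer is \emph{$y$-smooth} if it has no prime factor greater than $y$. Fix $k\geq2$ and forms
\begin{equation}\label{forms}
\psi_j(n,d)=a_jn+h_jd+c_j\qquad(1\leq j\leq k)
\end{equation}
with integer coefficients, where $a_j\geq1$ and the ratios $h_j/a_j$ are distinct. A typical very smooth number is divisible by every small prime, so we also assume that $\prod_j(a_jn+c_j)$ has no fixed prime divisor. Let $\omega_d(p)$ be the number of roots of $\prod_j\psi_j(n,d)$ modulo $p$, and put
\[
\Sing(d):=\prod_p\Big(1-\frac1p\Big)^{-k}\Big(1-\frac{\omega_d(p)}p\Big).
\]
We write $\log_3x$ for $\log\log\log x$, and set $\Lambda(n)=0$ for $n\leq0$.

\begin{theorem}\label{main}
There is a constant $C=C(k)$ with the following property. Let $x\to\infty$ and let
\[
\exp\big((\log_3x)^C\big)\leq Y\leq(\log x)^{1/10}.
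\]
Then for all $y\in[Y,Y^2]$ outside a set of logarithmic measure $o(\log Y)$, the formula
\begin{equation}\label{HLformula}
\sum_{n\leq x}\prod_{j=1}^k\Lambda(\psi_j(n,d))=(1+o(1))\,\Sing(d)\,x
\end{equation}
holds for all but a proportion $o(1)$ of the $y$-smooth integers $d\leq x$.
\end{theorem}

For the forms $n+(j-1)d$, the proof shows that a typical such $d$ is the difference of
\[
(1+o(1))\,(e^\gamma\log y)^{k-1}\frac x{\log^kx}
\]
progressions of $k$ primes with first term at most $x$. There are at most $(2\log x)^y$ integers up to $x$ which are $y$-smooth. For the smallest permitted $y$ this is less than $\exp((\log x)^\eps)$ for every $\eps>0$.

The average over $y$ can be made very short, and it is the following sharper statement that we shall prove.

\begin{theorem}\label{main2}
Let $\exp((\log_3x)^C)\leq y_1<\dots<y_m\leq(\log x)^{1/5}$. Suppose that, as $x\to\infty$,
\[
m\to\infty,\qquad \min_iy_{i+1}/y_i\to\infty,\qquad\log y_m/\log y_1\to1.
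\]
Choose $i\leq m$ uniformly at random, and then choose $d$ uniformly among the $y_i$-smooth integers up to $x$. Then \eqref{HLformula} holds with probability $1-o(1)$.
\end{theorem}

These theorems fall well short of the prime tuples conjecture, since they say nothing about any one value of $d$. Their proof uses four recent preprints, namely \cite{KKL,Leng,LSS,OpenAI}. We state what we take from each of them at the place where it is needed.

\section{An outline of the proof}

Smooth numbers are known to be orthogonal to nilsequences when $y$ exceeds a large power of $\log x$ (Matthiesen and Wang \cite{MW}). Our sets are much too thin for methods of that kind. They are also too thin for the usual generalised von Neumann theorem. The only additive structure we use is that if $d$ is $y$-smooth then so are $2d,3d,\dots,\lfloor y\rfloor d$. This shows that, for bounded functions, the count of progressions is controlled by a Gowers norm taken along progressions of step $d$ and length about $y$. Our task is to lengthen these progressions until they have $x^{1-o(1)}$ terms.

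The tool for this is Proposition \ref{TK}. Given many pairwise coprime numbers $q\leq H^{c}$, it says that the Gowers norm along the multiples of $q$ up to $H$ is on average the same as the norm along all integers up to $H$. A random smooth number can be written as $qd'$, where $d'$ is another random smooth number and $q$ is drawn from such a coprime family. Removing $q$ raises the length of the progression to a power $1+c'$. We must do this about $\log\log x$ times, so we cannot afford to lose even a constant factor at each step. The error in Proposition \ref{TK} is additive, and the lower bound on $y$ makes the errors summable. Passing from local to global structure one scale at a time is familiar from work on the Fourier uniformity of multiplicative functions \cite{MRT,Walsh}, but here the function is arbitrary.

This brings us to length $x^\eta$. A bounded number of applications of a concatenation theorem then brings us to length $x^{1-o(1)}$. The last of these compares different values of $y$, and is the only reason for the average over $y$. On progressions of this length the primes do not correlate with nilsequences, as we check in \S\ref{sec-primes}.

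It remains to pass from bounded functions to the primes. We follow the densification method of Conlon, Fox and Zhao \cite{CFZ}. It requires a Cauchy--Schwarz estimate for a sieve majorant, and the progressions of length $y$ are useless here because they rarely contain a prime. In \S\ref{sec-dens} we give an argument which uses only the commutativity of addition and the fact that there are more differences than any power of $\log x$.

\section{Smooth numbers and the $W$-trick}\label{sec-smooth}

Fix $y_1,\dots,y_m$ as in Theorem \ref{main2}, with $C\geq2$. All implied constants may depend on the forms \eqref{forms}, and $o(1)$ refers to $x\to\infty$. We write $[H]:=\{1,\dots,\lfloor H\rfloor\}$ and use $\E$ for averages. Put
\[
w:=y_1,\quad A:=\min_iy_{i+1}/y_i,\quad\kappa:=A^{-1/2},\quad Z:=x^\kappa,\quad X:=xe^{-\sqrt{\log x}}.
\]
We have $A\to\infty$ and $A=w^{o(1)}$, so that $\exp((\log x)^{9/10})\leq Z\leq x^{o(1)}$. By Mertens' theorem,
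\begin{equation}\label{mertens}
\sum_{w<p\leq y_m}1/p=o(1).
\end{equation}

We use the description of very smooth numbers as lattice points in a simplex, as in Ennola \cite{Ennola}. Let $y$ be one of the $y_i$ and let $r:=\pi(y)$. For a vector $u=(u_p)_{p\leq y}$ of non-negative reals, write
\[
|u|:=\sum_{p\leq y}u_p,\qquad d(u):=\prod_{p\leq y}p^{\lfloor u_p/\log p\rfloor}.
\]
Let $\mathcal D_y$ be the law of $d(u)$ when $u$ is uniform on $\{|u|\leq\log X\}$, and let $\mathcal D$ be the average of $\mathcal D_{y_1},\dots,\mathcal D_{y_m}$. Distances between laws are in total variation.

\begin{lemma}\label{smooth}
Let $d$ have law $\mathcal D_y$, and let $t\leq e^{\sqrt{\log x}}$ be $y$-smooth.
\begin{enumerate}
\item The laws of $td$ and $d$ differ by $O(r\log t/\log x)$.
\item The law of $td$ is within $o(1)$ of the uniform law on the $y$-smooth integers up to $x$.
\item No value of $d$ has probability greater than $(\log x)^{-r/2}$.
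\item If $p>y$ is prime, then $d$ lies in any given class modulo $p$ with probability $O(1/y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Multiplication by $t$ translates $u$ by a non-negative vector with sum $\log t$. The simplex and its translate share a proportion $(1-\log t/\log X)^r$ of their volume, which gives (1).

The fibres of $u\mapsto d(u)$ are boxes of volume $\prod_{p\leq y}\log p$. The union of those with $d(u)\leq x$ contains $\{|u|\leq\log X\}$ and lies in $\{|u|\leq\log x+O(y)\}$. These simplices have asymptotically equal volume, since $r=o(\sqrt{\log x})$. Together with (1) this gives (2). A single box has probability at most $(r\log y/\log X)^r$, which gives (3).

For (4), the numbers $td$ with $t\in[y]$ are distinct modulo $p$. By (1), the probability in question is therefore $O(1/y+r\log y/\log x)=O(1/y)$.
\end{proof}

\begin{lemma}\label{collision}
Let $v$ be a fixed non-zero integer linear form in independent samples from $\mathcal D$, and let $\Delta=Wv+c$, where $W:=\prod_{p\leq w}p$ and $c$ is a fixed integer. Then $\Delta=0$ with probability at most $(\log x)^{-\pi(w)/2}$. When $\Delta\neq0$, the sum
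\[
\sigma(\Delta):=\sum_{p>w,\ p\mid\Delta}1/p
\]
is at most $\log_3x+O(1)$, and it is $o(1)$ outside an event of probability $w^{-1/2}$.
\end{lemma}

\begin{proof}
Condition on all the samples except one which occurs in $v$. The first claim follows from Lemma \ref{smooth}(3). The primes above $\log^2x$ contribute $O(1/\log x)$ to $\sigma(\Delta)$, and this gives the second. The primes up to $y_m$ contribute $o(1)$ by \eqref{mertens}. By Lemma \ref{smooth}(4) the remaining primes contribute $O(w^{-1}\log_3x)$ on average, and we finish with Markov's inequality.
\end{proof}

We now apply the $W$-trick of \cite{GT}. Put $a:=a_1\cdots a_k$ and $t_j:=ah_j/a_j$. The $t_j$ are distinct integers, and
\[
\psi_j(Wn+b,aWd)=\ell_j(n+t_jd),\qquad\text{where }\ \ell_j(n):=a_j(Wn+b)+c_j.
\]
Call $b\in[W]$ \emph{admissible} if all the $a_jb+c_j$ are coprime to $W$. Let $N:=\lfloor x/W\rfloor$, and identify $\Z_N=\Z/N\Z$ with $[N]$. For admissible $b$ define $f_j:\Z_N\to\R$ by
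\[
f_j(n):=\frac{\phi(W)}W\log\ell_j(n)\quad\text{if $\ell_j(n)$ is a prime exceeding $x^{1/2}$},
\]
and $f_j(n):=0$ otherwise. Every estimate below is uniform in $b$.

\begin{theorem}\label{main3}
We have $\ \E_{d\sim\mathcal D}\big|\E_{n\in\Z_N}\prod_{j=1}^kf_j(n+t_jd)-1\big|=o(1)$.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{main} and \ref{main2} assuming Theorem \ref{main3}]
By Lemma \ref{smooth}(2) we may take the difference in Theorem \ref{main2} to be $aWd$ with $d\sim\mathcal D$. The part of $\Sing(aWd)$ coming from $p\leq w$ is
\[
\Sing_w=\frac{\#\{b\text{ admissible}\}}W\Big(\frac W{\phi(W)}\Big)^k\gg1.
\]
Lemma \ref{collision}, applied to the resultants $a_i\psi_j-a_j\psi_i$, shows that the rest of the product is $1+o(1)$ with probability $1-o(1)$. Splitting $n$ into classes modulo $W$ gives
\[
\sum_{n\leq x}\prod_j\Lambda(\psi_j(n,aWd))=\Sing_wWN\ \E_{b\text{ admissible}}\E_{n\in\Z_N}\prod_jf_j(n+t_jd)+o(x).
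\]
Here the error covers prime powers, small primes and the $O(WX)$ values of $n$ affected by wraparound. Theorem \ref{main2} now follows from Markov's inequality.

If Theorem \ref{main} fails then, for some fixed $\eps>0$ and arbitrarily large $x$, there is a set of $y\in[Y,Y^2]$ of logarithmic measure at least $\eps\log Y$ for which the relative error in \eqref{HLformula} exceeds $\eps$ for a proportion at least $\eps$ of the $d$. Some interval of logarithmic length $\sqrt{\log Y}$ meets this set in measure $\gg_\eps\sqrt{\log Y}$. From that intersection we can greedily pick $\lfloor(\log Y)^{1/4}\rfloor$ points whose logarithms are separated by $\gg_\eps(\log Y)^{1/4}$. This contradicts Theorem \ref{main2}.
\end{proof}

\section{Notation, and the proof of Theorem \ref{main3}}\label{sec-not}

For non-empty finite multisets $H_1,\dots,H_s$ of integers and $\varphi:\Z_N\to[-1,1]$, the \emph{box norm} is defined by
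\[
\|\varphi\|_{H_1,\dots,H_s}^{2^s}:=\E_{n\in\Z_N}\ \E_{h_i^0,h_i^1\in H_i\ (i\leq s)}\prod_{\omega\in\{0,1\}^s}\varphi\big(n+h_1^{\omega_1}+\dots+h_s^{\omega_s}\big).
\]
The inner average is non-negative for each $n$. We call the $H_i$ \emph{directions}, and sums of directions are counted with multiplicity. We use the Gowers--Cauchy--Schwarz inequality freely; see \cite[Appendix B]{GT-linear}. A function on an interval $I$ is extended by zero to a cyclic group whose order is a large constant multiple of $|I|$. Taking every direction to be that whole group gives the Gowers norm $U^s(I)$, up to constants.

Let $P(q,L)$ be the set of positive multiples of $q$ up to $L$, and put
\[
U_\varphi(q,L):=\|\varphi\|_{P(q,L),\dots,P(q,L)}^{2^k}\qquad(k\text{ directions}).
\]
We need three elementary facts.

\begin{itemize}
\item[(B1)] If $q\mid q'$ and $q'\leq L'\leq L$, then replacing a direction $P(q,L)$ by $P(q',L')$ decreases $\|\varphi\|^{2^s}$ by at most $O(L'/L)$. Indeed, $P(q,L)$ is within $O(L'/L)$ in law of $P(q,L)+P(q',L')$, and dropping the first summand can only increase the norm, by Cauchy--Schwarz.

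\item[(B2)] Let $s\geq2$. If the law of $h^0-h^1$ for $H_1$ is pointwise at most $R$ times the corresponding law for $H_1'$, then $\|\varphi\|_{H_1,H_2,\dots}^{2^s}\leq R\|\varphi\|_{H_1',H_2,\dots}^{2^s}$. This holds because the contribution of each value of $h^0-h^1$ is a power of a box norm, and so is non-negative.

\item[(B3)] Let $q_1,\dots,q_l$ have greatest common divisor $g$, and suppose that $L/q_i\geq q_1/g$ for all $i$. Then every element of $P(q_1,L)+\dots+P(q_l,L)$ has probability $O_l(g/L)$. Indeed, the sum of the last $l-1$ terms lies in any given class modulo $q_1$ with probability $O_l(g/q_1)$, and the first term takes any given value with probability $O(q_1/L)$. By (B2), this direction may be replaced by $P(g,2lL)$ at the cost of a constant factor.
\end{itemize}

Concatenation theorems were introduced by Tao and Ziegler \cite{TZ-concat}. We use the following quantitative form.

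\begin{theorem}[Kravitz, Kuca and Leng {\cite[\S4]{KKL}}]\label{concat}
Let $s\geq1$ and let $l$ be a power of $2$. There is an integer $t=t(s,l)\geq l$ with the following property. Let $H_{1,i},\dots,H_{s,i}$ be multisets depending on a random index $i$ from a finite set, and let $\varphi$ be a $1$-bounded function on a cyclic group with $\E_i\|\varphi\|_{H_{1,i},\dots,H_{s,i}}\geq\delta$. Take independent copies $i_1,\dots,i_t$ of $i$. Then the box norm of $\varphi$ with the directions
\[
\sum_{e\in I}H_{j,i_e}\qquad(j\in[s],\ I\subseteq[t],\ |I|=l)
\]
has expectation $\gg_{s,l}\delta^{O_{s,l}(1)}$.
\end{theorem}

For filtered nilmanifolds $G/\Gamma$, their complexity, and polynomial nilsequences $F(g(n)\Gamma)$, we follow the conventions of \cite{GT-orbits,LSS}.

\begin{theorem}[Leng, Sah and Sawhney {\cite[Theorem 1.2]{LSS}}]\label{inverse}
Let $s\geq2$ and $0<\delta<1/10$. Let $\varphi$ be $1$-bounded with $\|\varphi\|_{U^s([H])}\geq\delta$. Then for some $Q\leq\exp(\log^{O_s(1)}(1/\delta))$ there is a $1$-bounded nilsequence $\chi$ of degree $s-1$, of dimension at most $\log Q$, and with complexity and Lipschitz norm at most $Q$, such that $|\E_{n\in[H]}\varphi(n)\chi(n)|\geq1/Q$.
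\end{theorem}

For real $\varphi$ we may take $\chi$ to be real and the correlation to be positive.

\begin{definition}
A function $\chi:[N]\to[-1,1]$ is \emph{$M$-simple} if there are a $y_m$-smooth integer $q\leq Z^M$ and a partition of $[N]$ into at most $Z^M$ progressions of common difference $q$, on each of which $\chi$ is a nilsequence with degree, dimension, complexity and Lipschitz norm at most $M$.
\end{definition}

A translate in $\Z_N$ of an $M$-simple function is $O_M(1)$-simple. So is any fixed Lipschitz function, with values in $[-1,1]$, of boundedly many $M$-simple functions.

For a weight $\epsilon(d)\in[-1,1]$ write
\[
\T(g_1,\dots,g_k):=\E_{d\sim\mathcal D}\,\epsilon(d)\,\E_{n\in\Z_N}\prod_{j=1}^kg_j(n+t_jd).
\]
In the next three propositions $x$ is large in terms of $\delta$ or $M$, and the conclusions are uniform in the weight.

\begin{proposition}[Densification]\label{propA}
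For every $\delta>0$ there is $\delta'>0$ such that the following holds. Suppose that $|g_j|\leq f_j+1$ for all $j$ and that $|\T(g_1,\dots,g_k)|\geq\delta$. Then any chosen $g_i$ can be replaced by a function with values in $[-1,1]$ in such a way that $|\T|\geq\delta'$.
\end{proposition}

\begin{proposition}[Inverse theorem for smooth differences]\label{propB}
For every $\delta>0$ there is $M$ such that the following holds. If $\varphi_1,\dots,\varphi_k:\Z_N\to[-1,1]$ and $|\T(\varphi_1,\dots,\varphi_k)|\geq\delta$, then for each $j$ there is an $M$-simple $\chi$ with $\E\varphi_j\chi\geq1/M$.
\end{proposition}

\begin{proposition}[Primes against simple functions]\label{propC}
If $\chi$ is $M$-simple then $\E(f_j-1)\chi=o_M(1)$ for each $j$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main3} assuming these propositions]
We start with the boosting argument of \cite{TTV}. Given $\varphi:\Z_N\to[-1,1]$ and $M$, we claim that there is an $O_M(1)$-simple $\tilde\varphi$ with $|\E(\varphi-\tilde\varphi)\chi|<1/M$ for every $M$-simple $\chi$. Begin with $\tilde\varphi=0$. While some $\chi$ violates the inequality, add $\pm\chi/M$ to $\tilde\varphi$ and truncate to $[-1,1]$. Each step lowers $\E(\varphi-\tilde\varphi)^2$ by at least $M^{-2}$, so there are at most $M^2$ steps.

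Suppose the theorem fails along some sequence of $x$. Choose $\epsilon(d)$ to be the sign of the error and telescope. We obtain $|\T(g_1,\dots,g_k)|\gg1$, where $g_i=f_i-1$ for one index $i$ and $g_j\in\{f_j,1\}$ for the others. By Proposition \ref{propA} we may replace these others, one at a time, by functions $\varphi_j$ with values in $[-1,1]$.

Next replace each $\varphi_j$ in turn by $\tilde\varphi_j$. If $M$ is large enough at each step, this keeps at least half of the current lower bound for $|\T|$. For otherwise $\T$ would be large with $(\varphi_j-\tilde\varphi_j)/2$ in position $j$. Proposition \ref{propA} at position $i$, followed by Proposition \ref{propB}, would then contradict the choice of $\tilde\varphi_j$.

Finally fix a suitable $d$. We find that $f_i-1$ has correlation $\gg1$ with the $O(1)$-simple function $\prod_{j\neq i}\tilde\varphi_j(n+(t_j-t_i)d)$. This contradicts Proposition \ref{propC}.
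\end{proof}

\section{A sieve majorant, and densification}\label{sec-dens}

In this section we prove Proposition \ref{propA}. Let $\rho$ be a large constant, and let $z:=x^{1/\rho}$. Define
\[
\nu_j(n):=\prod_{w<p\leq z}\Big(1-\frac1p\Big)^{-1}\quad\text{if $\ell_j(n)$ has no prime factor up to $z$},
\]
and $\nu_j(n):=0$ otherwise. Mertens' theorem gives $f_j\ll\rho\nu_j$. In this section the constants implied by $\ll$ and $O(\cdot)$ do not depend on $\rho$.

\begin{lemma}[Linear forms estimate]\label{linforms}
Let $v_1,\dots,v_l$ be fixed distinct integer linear forms in independent samples $d_1,d_2,\dots$ from $\mathcal D$, and let $j_1,\dots,j_l\in[k]$. Then
\[
\E_{d_1,d_2,\dots}\Big|\E_{n\in\Z_N}\prod_{i=1}^l\nu_{j_i}(n+v_i)-1\Big|\ll_le^{-\rho/2}+o(1).
\]
\end{lemma}

\begin{proof}
Wraparound is negligible because $v_i=O(X)$. None of the forms $n\mapsto\ell_{j_i}(n+v_i)$ has a root modulo a prime $p\leq w$, and each has one root modulo a prime $p>w$. Two of these roots coincide only if $p$ divides a number $\Delta$ of the kind considered in Lemma \ref{collision}. The event that some $\Delta$ vanishes contributes $O((\log x)^{l-\pi(w)/2})=o(1)$.

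Otherwise let $\sigma$ be the sum of the $\sigma(\Delta)$. The fundamental lemma of the sieve \cite[\S6.5]{FI}, with level $N^{2/3}$, shows that the average over $n$ is
\[
\big(1+O_l(e^{-\rho/2})\big)\exp\big(O_l(\sigma+1/w)\big)+o(1).
\]
We have $\sigma=o(1)$ outside an event of probability $O(w^{-1/2})$. That event contributes $O(w^{-1/2}(\log\log x)^{O(1)})=o(1)$.
\end{proof}

\begin{lemma}[Cauchy--Schwarz]\label{CS}
Let $\theta$ be a pair of independent samples from $\mathcal D$, and let $\tau_0,\dots,\tau_l$ be fixed distinct integer linear forms in $\theta$. Suppose that $|\epsilon(\theta)|\leq1$, and that $|g_c|\leq\nu_{j_c}+1$ for $1\leq c\leq l$. Then, for some $\beta=\beta(l)>0$,
\[
\E_\theta\,\epsilon(\theta)\,\E_n(\nu_{j_0}-1)(n+\tau_0(\theta))\prod_{c=1}^lg_c(n+\tau_c(\theta))\ll e^{-\beta\rho}+o(1).
\]
\end{lemma}

\noindent\textit{Remark.} The variable $\theta$ is never shifted in the proof. The device resembles the one used to find short cycles in dense subgraphs of the hypercube \cite{Chung,Conlon}.

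\begin{proof}
We consider expressions
\[
I=\E_{\theta_1,\dots,\theta_e}\,\epsilon(\theta_1,\dots,\theta_e)\ \E_n\prod_{\mathbf w\in\mathcal W}F_{\mathbf w}\Big(n+\sum_{i=1}^e\tau_{\mathbf w_i}(\theta_i)\Big).
\]
Here the $\theta_i$ are independent copies of $\theta$, the weight is bounded by $1$, and $\mathcal W$ is a set of distinct words of length $e$ in the letters $0,\dots,l$. We call $F_{\mathbf w}$ the \emph{label} of $\mathbf w$. The quantity in the lemma has this shape with $e=1$. Distinct words give distinct linear forms, so Lemma \ref{linforms} applies to any subset of $\mathcal W$.

Suppose that every word with the letter $c$ in position $i$ is labelled $g_c$. Replace $n$ by $n-\tau_c(\theta_i)$. The factors belonging to these words no longer depend on $\theta_i$. Bound them by $\nu_{j_c}+1$ and apply Cauchy--Schwarz with this weight, duplicating $\theta_i$ to $\theta_i,\theta_i'$. The weight has average $O(1)$ by Lemma \ref{linforms}. Now replace $n$ by $n+\tau_c(\theta_i)+\tau_c(\theta_i')$. We get $|I|^2\ll I'$, where $I'$ has the same shape as $I$, with position $i$ split in two according to the following rule.
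\begin{itemize}
\item A word with $c$ in position $i$ becomes one word with $cc$ there, and its label becomes $\nu_{j_c}+1$.
\item A word with a letter $c'\neq c$ in position $i$ becomes two words, with $c'c$ and $cc'$ there. Both keep the old label.
\end{itemize}
The new words are again distinct.

We proceed in stages $c=1,\dots,l$, maintaining the following property at the start of stage $c$. For each $c'\geq c$, the letter $c'$ occurs exactly once in each word labelled $g_{c'}$, and in no other word. This is true initially.

In stage $c$ we apply the step above, with the letter $c$, to each position that exists at the start of the stage. Throughout the stage, among the positions not yet split, $c$ occurs exactly once in each word still labelled $g_c$ and in no other word. Each step is therefore legitimate, and no label $g_c$ remains at the end. The property is preserved for $c'>c$.

After $2^l-1$ steps every label is of the form $\nu_j+1$ or $\nu_{j_0}-1$, and the latter occurs at least once. Expand the product and apply Lemma \ref{linforms}. The main terms cancel, so the final expression is $O(e^{-\rho/2})+o(1)$.
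\end{proof}

\begin{proof}[Proof of Proposition \ref{propA}]
We have $\T(g_1,\dots,g_k)=\E g_iD$, where
\[
D(n):=\E_d\,\epsilon(d)\prod_{j\neq i}g_j(n+(t_j-t_i)d).
\]
Since $|g_j|\ll\rho(\nu_j+1)$, Cauchy--Schwarz gives $\delta^2\ll\rho^2\,\E(\nu_i+1)D^2$. Expanding $D^2$ and applying Lemma \ref{CS} with $l=2k-2$, we see that
\[
\E(\nu_i-1)D^2\ll\rho^{2k}e^{-\beta\rho}+o(1).
\]
Fix $\rho$ large in terms of $\delta$. Then $\E D^2\gg_\delta1$. Lemma \ref{linforms}, with four samples, gives $\E D^4\ll_\delta1$. By H\"older's inequality $\E|D|\gg_\delta1$, and we may replace $g_i$ by the sign of $D$.
\end{proof}

\section{A Tur\'an--Kubilius inequality for the Gowers norms}

The dual form of the Tur\'an--Kubilius inequality \cite{Elliott} compares the mean of a function with its means on the multiples of various primes. It needs the reciprocals of those primes to have a large sum. For the Gowers norms, it is enough that the moduli be numerous.

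\begin{proposition}\label{TK}
There is $c_0=c_0(k)\in(0,1/10)$ such that the following holds. Let $q_1,\dots,q_J$ be pairwise coprime integers in $(1,H^{c_0}]$. Then for all $d\geq1$ and all $\varphi:\Z_N\to[-1,1]$,
\[
\big|\E_{i\leq J}U_\varphi(dq_i,dH)-U_\varphi(d,dH)\big|\ll\exp\big(-(\log J)^{c_0}\big).
\]
\end{proposition}

We reduce this to the corresponding fact for nilsequences, whose proof is in the Appendix.

\begin{lemma}\label{nilTK}
Let $Q\geq10$ and $K\geq1$. Let $\Phi$ be a nilsequence on $\Z^l$ of degree at most $K$ and dimension at most $\log Q$, with complexity and Lipschitz norm at most $Q$. Then any family of pairwise coprime integers $q\in(1,H^{1/4K}]$ satisfying
\[
\big|\E_{\mathbf h\in P(q,H)^l}\Phi(\mathbf h)-\E_{\mathbf h\in[H]^l}\Phi(\mathbf h)\big|\geq1/Q
\]
has at most $\exp(\log^{O_{K,l}(1)}Q)$ members.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{TK}]
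We may take $H$ to be an integer. Suppose that the left-hand side is at least $\delta$, where $0<\delta<1/10$. Let $Q$ denote a quantity of size at most $\exp(\log^{O_k(1)}(1/\delta))$, which may change from line to line. We must show that $J\leq Q$, and may assume that $J$ exceeds any such quantity that arises.

For functions $\varphi_\omega$ on $I:=[(k+1)H]$, indexed by $\omega\in\{0,1\}^k$, put
\[
S_q:=\E_{n\in[H]}\E_{\mathbf h\in P(q,H)^{2k}}\prod_\omega\varphi_\omega(n+h_1^{\omega_1}+\dots+h_k^{\omega_k}),\qquad S:=\E_iS_{q_i}-S_1.
\]
For some $n_0\in\Z_N$ we have $|S|\geq\delta$ when every $\varphi_\omega(n)$ equals $\varphi(n_0+dn)$. We replace these functions by nilsequences one at a time. The method is to pass to a dual function, as in \cite{PP}; Manners \cite{Manners} calls it stashing.

Fix $\omega$, and write $S=H^{-1}\sum_{n\in I}\varphi_\omega(n)D(n)$, where $D$ is determined by the other functions and $|D|\leq2$. If $|S|\geq1/Q$ then $H^{-1}\sum_ID^2\geq1/Q$. In other words $|S|\geq1/Q$ with $D/2$ in position $\omega$. By the Gowers--Cauchy--Schwarz inequality,
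\[
U_{D/2}(1,H)\geq1/Q\qquad\text{or}\qquad\E_iU_{D/2}(q_i,H)\geq1/Q.
\]
In the second case apply Theorem \ref{concat} with $l=2$. As $J$ is large, we may fix distinct indices $i_1,\dots,i_t$ for which the resulting norm is at least $1/Q$. Its directions are sums $P(q,H)+P(q',H)$ with $q,q'$ coprime, and by (B3) their elements have probability $O(1/H)$.

In both cases (B2) now gives $\|D\|_{U^K(I)}\geq1/Q$ for some $K=K(k)\geq k$. By Theorem \ref{inverse}, $D$ correlates with a real nilsequence $\chi_\omega$. That is, $|S|\geq1/Q$ with $\chi_\omega$ in position $\omega$.

After $2^k$ such steps all the functions are nilsequences. Fix a suitable $n$, and let $\Phi(\mathbf h):=\prod_\omega\chi_\omega(n+h_1^{\omega_1}+\dots+h_k^{\omega_k})$. This is a nilsequence on $\Z^{2k}$, and at least $J/Q$ of the $q_i$ satisfy the inequality in Lemma \ref{nilTK}. If $c_0\leq1/4K$, that lemma gives $J\leq Q$.
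\end{proof}

\section{From short progressions to long ones}

In this section we prove Proposition \ref{propB}, taking $C:=2/c_0$. By symmetry we need only treat $\varphi:=\varphi_1$, and we write $U=U_\varphi$. A proportion at least $\delta/2$ of the $y\in\{y_1,\dots,y_m\}$ satisfy
\begin{equation}\label{goody}
\E_{d\sim\mathcal D_y}\Big|\E_n\prod_j\varphi_j(n+t_jd)\Big|\geq\delta/2.
\end{equation}
Until the last step we fix such a $y$, with $r=\pi(y)$. Let $\Sigma(s)$ be the simplex $\{|u|=s\}$ with its uniform probability measure, and put
\[
\NN(s,V):=\E_{u\in\Sigma(s)}U\big(d(u),d(u)e^V\big).
\]
Thus $e^V$ is the number of terms in the progressions along which the norm is taken.

\begin{lemma}[Generalised von Neumann]\label{start}
There is $s$ with $(1-\kappa)\log x\leq s\leq\log X$ such that $\NN(s,\tfrac12\log y)\geq\delta_1$, where $\delta_1>0$ depends only on $\delta$.
\end{lemma}

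\begin{proof}
Write the absolute value in \eqref{goody} using a sign $\epsilon(d)$. By Lemma \ref{smooth}(1) we may replace $d$ by $td$ and average over $t\in[y]$. For $e_1,\dots,e_k\in[y^{3/4}]$ make the substitution
\[
t\mapsto t+\sum_{j\geq2}e_j,\qquad n\mapsto n+de_1-\sum_{j\geq2}t_jde_j,
\]
which costs $o(1)$, and average over the $e_j$. The sign does not depend on $e_1$, and for $j\geq2$ the factor $\varphi_j$ does not depend on $e_j$. The argument of $\varphi$ is moved by $de_1+\sum_{j\geq2}(t_1-t_j)de_j$.

Apply Cauchy--Schwarz in each $e_j$, and then (B1). With $T:=\prod_{j\geq2}|t_1-t_j|$ we get $\E_dU(Td,Tdy^{1/2})\gg_\delta1$. Lemma \ref{smooth}(1) removes the factor $T$. Since $\kappa r\to\infty$, we have $|u|\geq(1-\kappa)\log x$ with probability $1-o(1)$, and we may condition on a suitable value of $|u|$.
\end{proof}

\begin{lemma}[Iterative step]\label{step}
Suppose that $\frac12\log x\leq s\leq\log x$ and $\frac12\log y\leq V\leq\frac1{100}\log x$. Then there are $v\in[c_0V/16,V]$ and $\lambda\in[0,v/2]$, with $\lambda\ll y$, such that
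\[
\NN(s,V)\leq\NN(s-v,V+v-\lambda)+O(\mathcal E).
\]
Here, for some $c=c(k)>0$,
\[
\mathcal E=\begin{cases}\exp(-c(\log y)^{c_0})&\text{if }V\leq s\log y/40r,\\[2pt] s/Vr+\exp\big(-(\log(s/V))^{c_0}\big)&\text{otherwise.}\end{cases}
\]
\end{lemma}

\begin{proof}
In each case we write $u\in\Sigma(s)$ as a uniform point $u'\in\Sigma(s-v)$ plus a non-negative vector of small support. Then $d(u)=qd(u')$, where $q$ is composed of the primes in that support. We shall arrange that
\[
v\leq c_0V/2,\qquad|\log q-v|\leq\lambda/2,\qquad\lambda\leq v/2.
\]
With $H:=e^{V+v-\lambda}$, these give $1<q\leq H^{c_0}$. By (B1),
\begin{equation}\label{shorten}
U\big(d(u),d(u)e^V\big)\leq U\big(qd(u'),d(u')H\big)+O(e^{-\lambda/2}).
\end{equation}
It will remain to apply Proposition \ref{TK} for each fixed $u'$.

\emph{Case 1: $V\leq s\log y/40r$.} Take $v:=c_0V/2$ and $\lambda:=(c_0/10)\log y$. Let $J$ be the number of primes up to $y^{c_0/20}$. Choose one such prime $p$ uniformly, and form $u$ by adding $v$ to the coordinate $u'_p$. For fixed $u'$ the $J$ possible values of $q$ are powers of distinct primes.

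We check that $u$ is nearly uniform on $\Sigma(s)$. For fixed $p$, its law is the uniform law conditioned on $u_p\geq v$. So its density is $R/\E R$, where $R$ counts the primes $p\leq y^{c_0/20}$ with $u_p\geq v$. Under the uniform law each of these events has probability
\[
\varpi=(1-v/s)^{r-1}\geq e^{-2rv/s}\geq y^{-c_0/40}.
\]
Any two of them hold together with probability $(1-2v/s)^{r-1}\leq\varpi^2$. Hence the variance of $R$ is at most $\E R=J\varpi$, and the two laws differ by at most $(J\varpi)^{-1/2}\leq y^{-c_0/100}$. The claim now follows from \eqref{shorten} and Proposition \ref{TK}.

\emph{Case 2: $V>s\log y/40r$.} Consider the following operation on a uniform point $u\in\Sigma(s')$. Choose $p$ with probability $u_p/s'$, and subtract from $u_p$ a uniformly random amount $\xi\in[0,u_p]$. The joint density of $(u,p,\xi)$ is constant on the set where $\xi\leq u_p$. It follows that $p$ is uniform among the $r$ primes and independent of $\xi$, and that $\xi/s'$ has density $r(1-t)^{r-1}$ on $[0,1]$. Moreover, given $p$ and $\xi$, the new point is uniform on $\Sigma(s'-\xi)$.

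Starting from a uniform $u\in\Sigma(s)$, perform this operation $e:=\lfloor c_0Vr/8s\rfloor$ times. Note that $e\gg\log y$. We obtain independent uniform primes $p_1,\dots,p_e$, amounts $\xi_1,\dots,\xi_e$ independent of these primes, and a point $u'$. Given the primes and the amounts, $u'$ is uniform on $\Sigma(s-v)$, where $v:=\sum\xi_i$.

The successive proportions removed are independent, with mean $1/(r+1)$ and variance at most $r^{-2}$. By Chebyshev's inequality $c_0V/16\leq v\leq c_0V/4$ with probability $1-O(1/e)$. We may therefore fix $\xi_1,\dots,\xi_e$ with $v$ in this range, so that the conditional mean of $U(d(u),d(u)e^V)$ is at least $\NN(s,V)-O(1/e)$. Take $\lambda:=2e\log y$, which is $O(y)$ and $o(V)$.

Now condition on $u'$ and on the pattern of coincidences among the $p_i$. The distinct primes among them form a uniformly random $e'$-tuple of distinct primes, for some $e'\leq e$. Order all $r$ primes at random and cut off $J:=\lfloor r/e\rfloor\geq s/V$ consecutive $e'$-tuples. This produces pairwise coprime $q_1,\dots,q_J$, each of which has the conditional law of $q$. The claim again follows from \eqref{shorten} and Proposition \ref{TK}.
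\end{proof}

Put $L:=x/Z^3$. For the rest of this section, implied constants may depend on $\delta$.

\begin{lemma}\label{poly-length}
There are $\eta=\eta(\delta)>0$ and $s\geq\frac12\log x$ such that $e^s\leq Lx^{-\eta/2}$ and $\E_{u\in\Sigma(s)}U(d(u),L)\gg1$.
\end{lemma}

\begin{proof}
Let $0<\eta<1/100$. Start from Lemma \ref{start} and apply Lemma \ref{step} until $V\geq\eta\log x$. Each step multiplies $V$ by a factor between $1+c_0/32$ and $2$, so there are $O(\log\log x)$ steps. The total decrease in $s$ is at most twice the total increase in $V$, so $s$ stays above $\frac12\log x$.

The errors from Case 1 add up to
\[
O\big(\log\log x\cdot\exp(-c(\log y)^{c_0})\big)=o(1),
\]
because $(\log y)^{c_0}\geq(\log_3x)^2$. Since $V$ grows geometrically, the errors from Case 2 add up to $O(1/\log y)$ plus a quantity which tends to zero with $\eta$. Choose $\eta$ so that the total is less than $\delta_1/2$.

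At the end $\NN(s,V)\geq\delta_1/2$. The sum $s+V$ has not increased, and has decreased by $O(y\log\log x)$. Hence $e^s\leq x^{1-\eta}$, while $d(u)e^V\geq x/Z^2$ for every $u\in\Sigma(s)$. Now apply (B1).
\end{proof}

Only boundedly many further steps are needed, so we can now afford the losses in Theorem \ref{concat}.

\begin{lemma}\label{blocks}
There are $T\geq2$ and $C_1\geq1$, depending only on $\delta$, and $y$-smooth integers $g_1,\dots,g_T\leq x^{1/10}$, such that
\[
\|\varphi\|_{P(g_1,C_1L),\dots,P(g_T,C_1L)}\gg1
\]
and the $(y/A)$-smooth part of each $g_i$ is at most $Z^{O(1)}$.
\end{lemma}

\begin{proof}
Divide the primes up to $y$ into $B:=\lceil4/\eta\rceil$ blocks whose sizes differ by at most one. A uniform point of a simplex is a normalised vector of independent exponential variables. By the law of large numbers, the sums $s_1,\dots,s_B$ of the $u_p$ over the blocks are all at most $\frac\eta2\log x$ with probability $1-o(1)$. Condition on values with this property for which the lower bound of Lemma \ref{poly-length} persists. Then $d(u)=d_1\cdots d_B$, where the $d_\beta\leq e^{s_\beta}$ are independent and each comes from a uniform point of a simplex.

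Two further facts hold with probability $1-o(1)$. First, the greatest common divisor of $16$ independent copies of $d_\beta$ is at most $e^{s_\beta/10}$. This is because the minimum of $16$ standard exponential variables has mean $1/16$. Secondly, the $(y/A)$-smooth part of $d_\beta$ is at most $Z$. This is because its logarithm has mean $O(A^{-1}\log x)$.

We prove the following by induction on $\beta=0,\dots,B$. There are $O(1)$ integers $g_i\leq e^{(s_1+\dots+s_\beta)/10}$, all $y$-smooth and with $(y/A)$-smooth parts at most $Z^\beta$, such that the box norm of $\varphi$ with directions
\[
P(g_id_{\beta+1}\cdots d_B,\,32^\beta L)
\]
has expectation $\gg1$. For $\beta=0$ we take $k$ copies of $1$, and the case $\beta=B$ is the lemma.

Assume the statement for $\beta-1$. For each value of $d':=d_{\beta+1}\cdots d_B$, apply Theorem \ref{concat} with $l=16$ and with $d_\beta$ as the random index. Each new direction is a sum of $16$ progressions $P(g_id'd_\beta^{(e)},32^{\beta-1}L)$, where the $d_\beta^{(e)}$ are independent copies of $d_\beta$. Each of these has at least $x^{\eta/2}\geq d_\beta^{(e)}$ as the ratio of its length to its step, since $g_id'd_\beta^{(e)}\leq e^s$. By (B3) we may replace the direction by
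\[
P\big(g_id'\gcd\nolimits_ed_\beta^{(e)},\,32^\beta L\big).
\]
Average over $d'$. We can then fix the copies $d_\beta^{(e)}$ so that the two facts above hold for all of them and the expectation over $d'$ is still $\gg1$. The numbers $g_i\gcd_ed_\beta^{(e)}$ are the required integers.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propB}]
Lemma \ref{blocks} gives integers $g_i(y)$ for each of the $\gg m$ values of $y$ satisfying \eqref{goody}. Apply Theorem \ref{concat} with $l=2$ and with $y$ as the random index. As $m\to\infty$, we may fix distinct copies of $y$ for which the resulting norm is $\gg1$.

If $y<y'$ are two of these, then $\gcd(g_i(y),g_i(y'))$ is $(y'/A)$-smooth, and hence is at most $Z^{O(1)}$. By (B3), $\varphi$ has box norm $\gg1$ in $K=O(1)$ directions $P(g,4C_1L)$, where each $g$ is $y_m$-smooth and at most $Z^{O(1)}$. Let $q$ be the product of these $g$, and let $H:=\lfloor L/qZ\rfloor$. By (B1) we may replace every direction by $q[H]$. Then (B2) gives
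\[
\E_{n\in\Z_N}\|\varphi(n+q\,\cdot)\|_{U^K([(K+1)H])}\gg1.
\]
Since $qH=o(N)$, all but $o(N)$ elements of $[N]$ can be covered by disjoint progressions of difference $q$ and length $(K+1)H$. There are $Z^{O(1)}$ of them. After a suitable translation of this family in $\Z_N$, the $U^K$ norm of $\varphi$ is $\gg1$ on a proportion $\gg1$ of its members. On each such member let $\chi$ be the nilsequence supplied by Theorem \ref{inverse}, and let $\chi=0$ elsewhere. Then $\chi$ is $O(1)$-simple and $\E\varphi\chi\gg1$.
\end{proof}

\section{Correlation estimates for the primes}\label{sec-primes}

It remains to prove Proposition \ref{propC}. The argument is that of Green and Tao \cite{GT-MN}, run with larger parameters. We can afford these because of the following theorem.

\begin{theorem}[OpenAI \cite{OpenAI}]\label{QRH}
No Dirichlet $L$-function has a zero with real part greater than $7/8$.
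\end{theorem}

By the usual contour arguments this gives, uniformly in $q$ and $e$,
\begin{equation}\label{PNT}
\sum_{\substack{n\leq T\\n\equiv e\ (q)}}\mu(n)\ll T^{9/10},\qquad\sum_{\substack{n\leq T\\n\equiv e\ (q)}}\Lambda(n)=\frac{T\,\mathbf 1_{(e,q)=1}}{\phi(q)}+O(T^{9/10}).
\end{equation}

Throughout this section $\chi$ is a $1$-bounded nilsequence of bounded degree, dimension, complexity and Lipschitz norm, and constants may depend on these bounds. We quote two results.

\begin{itemize}
\item[(N1)] Let $E\geq1$ be fixed, let $R_0\geq2$, and let $H$ exceed a large power of $R_0$. There are $R\in[R_0,R_0^{O_E(1)}]$ and a partition of $[H]$ into progressions $P$, all with the same difference, which is at most $R$, and of length at least $H/R^{O(1)}$, such that
\[
\chi=c_P+\chi_P+O(1/R_0)\quad\text{on }P.
\]
Here $c_P$ is a constant with $|c_P|\leq1$. The nilsequence $\chi_P$ has complexity and Lipschitz norm $R^{O(1)}$. It comes from a function of mean zero and an orbit which is totally $R^{-E}$-equidistributed on $[H]$. In particular its sum over any progression in $[H]$ is $O(HR^{O(1)-E})$. The exponents $O(1)$ do not depend on $E$. This is the factorisation theorem \cite[Theorem 1.19]{GT-orbits}, in the form derived in \cite[\S2]{GT-MN}.

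\item[(N2)] In this situation $\sum_{n\in P}\mu(n)\chi_P(n)\ll R^{O(1)-cE}H\log H$ for some $c>0$ \cite[Proposition 2.1]{GT-MN}.
\end{itemize}

\begin{lemma}\label{MN}
There is $c>0$ such that $\sum_{n\in P}\mu(n)\chi(n)\ll T^{1-c}$ for every progression $P\subseteq[T]$.
\end{lemma}

\begin{proof}
A congruence condition is an average of additive characters, and these can be absorbed into $\chi$. So we may take $P=[T]$. Apply (N1) with $H=T$, with $E$ a large constant, and with $R_0$ a small enough power of $T$ that there are at most $T^{1/20}$ progressions. The constants $c_P$ contribute $O(T^{19/20})$ by \eqref{PNT}. The remaining terms contribute $O(R_0^{-1}T\log T)$ by (N2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{propC}]
Consider the progressions, of common difference $q$, on which the given simple function is a nilsequence. Those shorter than $N/Z^{M+1}$ contribute $o(1)$. On those where $\ell_j$ is not coprime to $q$ we have $f_j=0$, and by \eqref{mertens} they cover $o(N)$ integers. It therefore suffices to prove that
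\begin{equation}\label{target}
\sum_{n\in[H]}\Big(\frac{\phi(W)}W\Lambda(q_0n+b_0)-1\Big)\chi(n)=o(H).
\end{equation}
Here $q_0$ is a $y_m$-smooth multiple of $W$, we have $(b_0,q_0)=1$ and $H\geq x/Z^{O(1)}$, and the numbers $q_0n+b_0$ are positive and $O(x)$. By \eqref{mertens}, $q_0/\phi(q_0)=(1+o(1))W/\phi(W)$. In what follows, arithmetic functions summed over $n$ are evaluated at $q_0n+b_0$.

Apply (N1) with $R_0=Z$, so that $R=x^{o(1)}$. Let $D:=R^B$, where $B$ is a large constant and $E$ is larger still. Split $\Lambda(n')=-\sum_{e\mid n'}\mu(e)\log e$ as $\Lambda^\sharp+\Lambda^\flat$, according as $e\leq D$ or $e>D$.

In a sum of $\Lambda^\flat\chi$ over one of the progressions $P$, fix the complementary divisor $e'\ll x/D$. Then $e$ runs over a progression, and $\chi((ee'-b_0)/q_0)$ is a nilsequence in $e$ on the same nilmanifold, because a polynomial sequence extends to real arguments. Lemma \ref{MN} and partial summation give
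\[
\sum_{n\in P}\Lambda^\flat\cdot(\chi-c_P)\ll\sum_{e'\ll x/D}(x/e')^{1-c}\log x\ll xD^{-c}\log x.
\]
There are $R^{O(1)}$ progressions and $x/H\leq R^{O(1)}$. So these terms add up to $o(H)$ if $B$ is large, independently of $E$.

We have $\sum_{n\in[H]}|\Lambda^\sharp|\ll H\log^2x$, so the error $O(1/Z)$ in (N1) is harmless. Each divisor $e\leq D$ restricts $n$ to a progression, and hence $\sum_{n\in P}\Lambda^\sharp\chi_P\ll HD^2R^{O(1)-E}$. For large $E$ we conclude that
\begin{equation}\label{major}
\sum_{n\in[H]}\Lambda\chi=\sum_Pc_P\sum_{n\in P}\Lambda+o(H).
\end{equation}

Let $z_0:=\log^2x$. Let $\Lambda_0$ equal $\prod_{p\leq z_0}(1-1/p)^{-1}$ on integers with no prime factor up to $z_0$, and zero elsewhere. By the fundamental lemma, $\Lambda_0$ is a sum over divisors up to $Z$ with coefficients $O(\log z_0)$, plus an error whose absolute values sum to $o(H)$. The argument used for $\Lambda^\sharp$ shows that \eqref{major} also holds for $\Lambda_0$.

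We compare the two main terms. Each $P$ corresponds to a residue class to the same modulus $q_1=x^{o(1)}$, and $\sum_{p\mid q_1,\,p>z_0}1/p\leq1/\log x$. If the class is reduced, then the sums of $\Lambda$ and $\Lambda_0$ over $P$ are both $(1+o(1))|P|q_1/\phi(q_1)$, by \eqref{PNT} and the fundamental lemma. If it is not reduced, then the sum of $\Lambda$ is negligible, and $\Lambda_0$ vanishes on $P$ unless the class is divisible by a prime $p\mid q_1$ with $p>z_0$. Such primes do not divide $q_0$, so these classes cover $O(H/\log x)$ values of $n$. As $\Lambda_0\ll\log\log x$, they too are negligible. Since $\sum_{n\in[H]}\Lambda\ll HW/\phi(W)$, we may replace $\Lambda$ by $\Lambda_0$ in \eqref{target}.

Finally let $F(n):=\frac{\phi(W)}W\Lambda_0(q_0n+b_0)$, and fix $K$. Let $\Omega\subseteq\{0,1\}^K$. By the fundamental lemma, the average of $\prod_{\omega\in\Omega}F(n+\omega\cdot\mathbf h)$ over the $K$-dimensional cubes in $[H]$ is
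\[
(1+o(1))\prod_{p>w,\ p\mid q_0}\Big(1-\frac1p\Big)^{-|\Omega|}\prod_{w<p\leq z_0,\ p\nmid q_0}\big(1+O(p^{-2})\big)=1+o(1).
\]
Hence $\|F-1\|_{U^K([H])}=o(1)$, and also $\E|F-1|\ll1$. If $K$ exceeds the degree of $\chi$, then $\chi$ can be approximated uniformly, to any fixed accuracy, by a function of bounded $(U^K)^*$ norm; see \cite[\S11]{GT-linear} and \cite{GTZ}. Therefore $\sum_{n\in[H]}(F-1)\chi=o(H)$, which proves \eqref{target}.
\end{proof}

\section{Further remarks}

The lower bound on $y$ enters mainly through Lemma \ref{poly-length}, where $\log\log x$ errors are added together. We expect Theorem \ref{main} to remain true when $y$ tends to infinity arbitrarily slowly, and for every $y$ in place of almost every $y$. We have not proved either statement.

A set of differences of size $(\log x)^{k-1-\eps}$ is beyond any method of this type. By the upper bound sieve, only a proportion $o(1)$ of the primes begin a $k$-term progression with difference in such a set. One could remove all these progressions by deleting those primes, and this would affect neither Proposition \ref{propA} nor Proposition \ref{propC}.

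Theorem \ref{QRH} is used only through \eqref{PNT}, and any fixed zero-free half-plane would serve equally well. Propositions \ref{propA}, \ref{propB} and \ref{TK} do not depend on it, and the last two are statements about arbitrary bounded functions.

\appendix
\section{Proof of Lemma \ref{nilTK}}

Here $Q$ denotes a quantity bounded by $\exp(\log^{O_{K,l}(1)}Q_0)$, where $Q_0$ is the parameter in the lemma. It is enlarged a bounded number of times. All dimensions are at most $\log Q$, so a bound of the form $Q^{(\dim G)^{O(1)}}$ is again of this type. Let $G$ be $s$-step nilpotent, and let $G_{(s)}$ be the $s$th term of its lower central series.

We use Leng's equidistribution theorem \cite{Leng}, which is also stated in \cite[\S5]{LSS}, together with two standard companions from the appendices of those papers. In all three statements the complexity and the Lipschitz norm are at most $Q$.

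\begin{itemize}
\item[(L1)] Up to a uniform error of any prescribed size $1/Q$, a function on $G/\Gamma$ is a sum of at most $Q$ functions of Lipschitz norm at most $Q$, each having a $G_{(s)}$-vertical frequency of height at most $Q$.

\item[(L2)] Suppose that $F$ has $G_{(s)}$-vertical frequency $\xi$ of height at most $Q$, that $|\E_{\mathbf h\in[H]^l}F(g(\mathbf h)\Gamma)|\geq1/Q$, and that $H$ exceeds a suitable $Q$. Then there are at most $\dim G$ horizontal characters $\eta_i$ of height at most $Q$, with $\|\eta_i\circ g\|_{C^\infty[H]}\leq Q$, such that $\xi$ vanishes on $G'_{(s)}$. Here $G':=\bigcap_i\ker\eta_i$, and the $\eta_i$ are regarded as maps to $\R$.

\item[(L3)] Given horizontal characters with these bounds, we can write $g=\zeta g'\gamma$, where $\zeta$ is $(Q,H)$-smooth, $g'$ is a polynomial sequence in $G'$, and $\gamma$ is $Q$-rational with $\gamma\Gamma$ periodic of period at most $Q$.
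\end{itemize}

\begin{proof}[Proof of Lemma \ref{nilTK}]
We induct on $s\leq K$. Suppose that the family has more than $Q$ members, for a large enough $Q$. In particular $H^{1/4K}>Q$. By (L1) and the pigeonhole principle we may assume that $\Phi=F(g(\cdot)\Gamma)$, where $F$ has a vertical frequency $\xi$.

We claim that there are characters $\eta_i$ as in the conclusion of (L2). This is immediate if $|\E_{[H]^l}\Phi|\geq1/2Q$. Otherwise (L2) applies to $\mathbf h\mapsto g(q\mathbf h)$ on $[H/q]^l$ for each $q$ in the family. There are at most $Q$ possible tuples of characters, so two coprime members $q,q'$ give the same tuple.

Let $\eta$ belong to this tuple, and write $\eta\circ g(\mathbf h)=\sum_{\mathbf j}\alpha_{\mathbf j}\mathbf h^{\mathbf j}$. After multiplying $\eta$ by a bounded positive integer, we have
\[
\|q^{|\mathbf j|}\alpha_{\mathbf j}\|_{\R/\Z}\leq Q(q/H)^{|\mathbf j|}\qquad(\mathbf j\neq0).
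\]
Thus $\alpha_{\mathbf j}$ is within $QH^{-|\mathbf j|}$ of a rational with denominator dividing $q^{K}$. The same holds for $q'$. The two rationals differ by at most $2Q/H<(qq')^{-K}$, so they are equal. Since $q$ and $q'$ are coprime, their common value is an integer. Hence $\|\eta\circ g\|_{C^\infty[H]}\leq Q$, and the claim follows.

Now apply (L3), and let $q^*\leq Q$ be the period of $\gamma\Gamma$. Discard the $O(\log Q)$ members of the family which are not coprime to $q^*$. Partition $[H]^l$ into at most $Q$ products $\mathcal B$ of progressions of difference $q^*$, on each of which $\gamma\Gamma$ equals a constant $\gamma_0\Gamma$ and $\zeta$ is very close to a constant $\zeta_0$. Up to a negligible uniform error, on $\mathcal B$ we have
\[
\Phi(\mathbf h)=\Phi_{\mathcal B}(\mathbf h):=F\big(\zeta_0\gamma_0\cdot\gamma_0^{-1}g'(\mathbf h)\gamma_0\,\Gamma\big).
\]
The subgroup $G'$ is normal and $Q$-rational. The function $F(\zeta_0\gamma_0\,\cdot)$ still has vertical frequency $\xi$, so it is invariant under $G'_{(s)}$. Therefore $\Phi_{\mathcal B}$ is a nilsequence on a nilmanifold of the group $G'/G'_{(s)}$, which has step at most $s-1$. Its complexity and Lipschitz norm are at most $Q$.

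By the pigeonhole principle there is one $\mathcal B$ such that, for a proportion at least $1/Q$ of the family, the averages of $\mathbf 1_{\mathcal B}\Phi_{\mathcal B}$ over $P(q,H)^l$ and over $[H]^l$ differ by at least $1/Q$.

If $s=1$ then $\Phi_{\mathcal B}$ is constant. As $(q,q^*)=1$, the two averages differ by $O(Qq/H)$, which is a contradiction. If $s\geq2$, smooth the edges of $\mathcal B$ so that $\mathbf 1_{\mathcal B}$ becomes a $Q$-Lipschitz function of $\mathbf h/2H$ and $\mathbf h/q^*$ modulo $1$. This has a negligible effect on all the averages concerned. The product is then a nilsequence of step at most $s-1$, and the inductive hypothesis bounds the size of the family.
\end{proof}

\end{document}
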